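\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\df}{\textbf}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Repairing and Counting Random Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far a nearly maximum matching of the random graph $G(n,c/n)$ can be from a maximum one. For every $c\neq e$ we show that, with high probability, every matching that is $k$ edges short of maximum can be made maximum by changing $O(k\log(en/k))$ edges. In particular, every non-maximum matching has an augmenting path of length $O(\log n)$, which was previously known for $c<1$ and for large $c$. At $c=e$ the logarithmic bound is false, but a weaker form of stability survives. We deduce that for every $c$ the number of maximum matchings has an exponential growth rate, equal to the value predicted by Zdeborov\'a and M\'ezard. The proofs rest on Holroyd and Martin's analysis of games on Galton-Watson trees: long augmenting paths come from forced lines of play, and these form a branching process that is critical only at $c=e$.
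\end{abstract}

\maketitle

\section{Introduction}

A nearly optimal solution of a combinatorial problem need not resemble any optimal one. Can this happen for matchings in a typical sparse graph? We answer this question by relating it to the length of a game on a random tree. The answer settles two open problems, one about matching algorithms and one about counting.

Let $\nu(G)$ be the size of a maximum matching of a finite graph $G$. The \df{deficiency} of a matching $M$ is $\nu(G)-|M|$, and a vertex not covered by $M$ is \df{exposed}. An \df{augmenting path} joins two exposed vertices, and its edges lie alternately outside and inside $M$. Let $L(G)$ be the least integer such that every non-maximum matching has an augmenting path of at most that length.

The \df{repair cost} $R_G(k)$ is the least integer such that every matching $M$ of deficiency at most $k$ satisfies $|M\sd M^*|\leq R_G(k)$ for some maximum matching $M^*$. If $M$ has deficiency $k$ then $M\sd M^*$ contains $k$ vertex-disjoint augmenting paths, so one of them has length at most $R_G(k)/k$. Repair can be expensive: on a path with an even number $n$ of vertices, $R_G(1)=L(G)=n-1$.

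Throughout, $G_n=G(n,c/n)$ is the Erd\H{o}s-R\'enyi graph with $c>0$ fixed. Constants may depend on $c$, and \df{whp} means with probability tending to $1$ as $n\to\infty$.

Bast, Mehlhorn, Sch\"afer and Tamaki \cite{BMST} proved that whp $L(G_n)=O(\log n)$ when $c$ exceeds a constant somewhat larger than $30$. The same bound is trivial for $c<1$, where all components are small. The range in between was left open. It turns out to contain exactly one exception.

\begin{thm}[Repair]\label{repair}
Let $c\neq e$. There is a constant $C$ such that whp
\[
R_{G_n}(k)\leq Ck\log(en/k)\qquad\text{for all }1\leq k\leq n.
\]
In particular, whp every matching of deficiency $k\geq1$ has an augmenting path of length at most $C\log(en/k)$, and so $L(G_n)=O(\log n)$.
\end{thm}

The order $\log n$ cannot be improved, since $G_n$ has components that are paths of logarithmic length.

\begin{thm}[Critical point]\label{critical}
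Let $c=e$.
\begin{enumerate}[\rm (i)]
\item We have $L(G_n)/\log n\to\infty$ in probability.
\item For every $\delta>0$ there is $\epsilon>0$ such that whp $R_{G_n}(\epsilon n)\leq\delta n$.
\end{enumerate}
\end{thm}

We turn next to counting. Let $m_k(G)$ be the number of matchings with $k$ edges, so that $m_\nu(G)$ is the number of maximum matchings. Let $\rho_c$ be the limiting eigenvalue distribution of the adjacency matrix of $G_n$ (see \cite{KSV}).

\begin{thm}[Counting]\label{count}
For every $c>0$,
\[
\frac1n\log m_\nu(G_n)\;\longrightarrow\;\sigma(c):=\int_{\theta\neq0}\log|\theta|\,d\rho_c(\theta)
\]
in probability, and the integral converges absolutely.
\end{thm}

This confirms the prediction of Zdeborov\'a and M\'ezard \cite{ZM}. They applied the cavity method to the \df{monomer-dimer model}, which gives weight $z^{|M|}$ to each matching $M$, and let $z\to\infty$. For fixed $z$ their calculation is known to be correct \cite{AC,BLS}. The limiting free energy can be written as $\Phi(z)=\frac12\int\log(1+z\theta^2)\,d\rho_c$, and the entropy $\Phi(z)-z\Phi'(z)\log z$ tends to $\sigma(c)$ by dominated convergence. The open problem was whether the limits in $n$ and $z$ can be exchanged. Local convergence of the graphs does not justify such an exchange, even for regular bipartite graphs \cite{ACFK}.

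Theorem~\ref{repair} also has algorithmic consequences.

\begin{cor}[Algorithms]\label{alg}
Let $c\neq e$. Whp $G_n$ has the following properties.
\begin{enumerate}[\rm (i)]
\item From any initial matching, the Micali-Vazirani algorithm finds a maximum matching in $O(\log n)$ phases.
\item A maximum matching can be sampled, within total variation distance $\epsilon$ of uniform, in time polynomial in $n$ and $\log(1/\epsilon)$.
\end{enumerate}
\end{cor}

Here is why the number $e$ appears. Two players take turns moving a token away from the root of a Poisson$(c)$ Galton-Watson tree, and a player with no move loses. Let $N$, $P$ and $D$ be the probabilities of a first-player win, a second-player win and a draw. Holroyd and Martin \cite{HM} identify $N$ and $1-P$ as the extreme fixed points of the second iterate of $x\mapsto1-e^{-c(1-x)}$. They relate the length of the game to a branching process of forced moves, whose mean is given by the derivative of this iterate. At the extreme fixed points the derivative is $c^2P(1-N)$. This equals $1$ at $c=e$ and is less than $1$ on \emph{both} sides.

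We use this picture twice. The won and lost positions correspond to a part of $G_n$ where a matching can be repaired at a cost bounded by the length of the game. The drawn positions form a core. In the core, a search for an augmenting path can stay narrow only by following forced moves, so subcriticality makes it spread exponentially.

Two questions remain. What is the true order of $L(G_n)$ at $c=e$? And what happens for other degree distributions? The second iterate may then have more than three fixed points \cite{HM}, and our proof of Proposition~\ref{expand} would not apply.

\subsection*{Background and related work}

Motwani \cite{Motwani} showed that augmenting paths are short in random graphs of at least logarithmic average degree, and \cite{BMST} extended this to large constant degree. For large $c$, Chebolu, Frieze and Melsted \cite{CFM} find a maximum matching in linear expected time. Their result concerns a particular algorithm, whereas Theorem~\ref{repair} concerns every matching.

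Leaf removal, the recursion behind it, and the threshold $e$ are due to Karp and Sipser \cite{KS}. The core was analysed by Aronson, Frieze and Pittel \cite{AFP}, and at $c=e$ by Budzinski and Contat \cite{BC}. Frieze and Pittel \cite{FP} showed that random graphs of minimum degree two have essentially perfect matchings; we recover this for the core along the way. Bordenave, Lelarge and Salez \cite{BLS} computed the matching number of locally tree-like graphs, and we use their formula. Enriquez, Liu, M\'enard and Perchet \cite{ELMP} study local limits of maximum matchings selected by random edge weights.

That expansion gives short augmenting paths is a familiar principle, used for example in \cite{BMST,LN,Motwani}. So is the passage from short augmenting paths to counting: see Jerrum and Sinclair \cite{JS}, and Ab\'ert, Csikv\'ari, Frenkel and Kun \cite{ACFK}, who prove the analogue of Theorem~\ref{count} for regular bipartite expanders. The difficulty here is that $G_n$ is neither bipartite nor an expander, and that even its core has many vertices of degree two.

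\section{Peeling and the game}

In this section we reduce the problem to a smaller graph, and compute the law of that graph. We write $|H|$ for the number of vertices of $H$.

Let $H_0=G$. In \df{round} $t$ we obtain $H_{t+1}$ from $H_t$ by deleting all vertices of degree at most one and all neighbours of leaves. The graph $K=H_\infty$ that eventually remains is the \df{core}.

We divide the deleted vertices into two classes $A$ and $I$. In each round the neighbours of leaves go into $A$, except that from a component consisting of one edge we put only one end into $A$. The other deleted vertices go into $I$. For each $a\in A$ choose an adjacent leaf $a^*\in I$ from the same round. The edges $aa^*$ form a matching, and every edge lost in a round meets an $A$-vertex of that round. Hence for $t\leq t'\leq\infty$,
\begin{equation}\label{nu}
\nu(H_t)=\nu(H_{t'})+|A\cap(H_t\setminus H_{t'})|.
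\end{equation}
It follows that restricting a matching of $H_t$ to $H_{t'}$ cannot increase its deficiency.

\begin{lemma}[Peeling]\label{peel}
For any finite graph and any $t,k\geq0$,
\[
R_{H_t}(k)\leq R_{H_{t+1}}(k)+4k,\qquad R_{H_t}(k)\leq R_K(k)+2|H_t\setminus K|.
\]
\end{lemma}

\begin{proof}
Let $M$ be a matching of $H_t$ of deficiency at most $k$, and let its restriction $M'$ to $H_{t+1}$ have deficiency $k'$. Among the $A$-vertices of round $t$, suppose that $i$ are exposed and that $j$ pairs are matched to each other. By \eqref{nu}, $k'+i+j\leq k$.

Switch $M'$ along $k'$ disjoint augmenting paths, of total length at most $R_{H_{t+1}}(k)$, to get a maximum matching $M''$ of $H_{t+1}$. It covers $2k'$ new vertices. Add to $M''$ each edge of $M$ that has exactly one end in the $A$-vertices of round $t$ and is disjoint from $M''$. Then match each remaining $A$-vertex $a$ of this round to $a^*$. The result is maximum by \eqref{nu}. Outside $H_{t+1}$ we changed at most $4k'+i+3j\leq4k$ edges.

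For the second bound, repair the restriction of $M$ to $K$, and replace all other edges of $M$ by the edges $aa^*$.
\end{proof}

Now suppose that the graph is a locally finite tree. For a neighbour $u$ of $v$, play the game from $u$, with all moves directed away from $v$. Call $u$ an \df{$\cN_j$-neighbour} or a \df{$\cP_j$-neighbour} of $v$ if the first or second player respectively can win in fewer than $j$ moves. As in \cite{HM}, the classes $\cN_0$ and $\cP_0$ are empty; a vertex is in $\cN_{j+1}$ if and only if some child is in $\cP_j$; and it is in $\cP_{j+1}$ if and only if every child is in $\cN_j$.

\begin{lemma}[Survivors]\label{game}
On a tree, for $t\geq1$, a vertex $v$ lies in $H_t$ if and only if it has no $\cP_{2t-1}$-neighbour and has at least two neighbours outside $\cN_{2t-2}$. In that case its neighbours in $H_t$ are exactly those outside $\cN_{2t}$.
\end{lemma}

\begin{proof}
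The first statement is clear for $t=1$. Assume it for $t$, and let $u$ be a neighbour of $v\in H_t$. Seen from $u$, the vertex $v$ is in neither $\cP_{2t-1}$ nor $\cN_{2t}$. Since $u\notin\cP_{2t-1}$, it has a child outside $\cN_{2t-2}$. So $u\in H_t$ if and only if $u$ has no child in $\cP_{2t-1}$, that is, $u\notin\cN_{2t}$. This is the second statement.

Such a vertex $u$ is a leaf of $H_t$ if and only if all its children are in $\cN_{2t}$, that is, $u\in\cP_{2t+1}$. This gives the first statement for $t+1$, since its conditions imply those for $t$.
\end{proof}

On the Poisson$(c)$ tree, let $a_t$ and $b_t$ be the probabilities of $\cP_{2t-1}$ and $\cN_{2t}$. Then
\[
b_0=0,\qquad a_t=e^{-c(1-b_{t-1})},\qquad b_t=1-e^{-ca_t}.
\]
We have $a_t\uparrow P$ and $b_t\uparrow N$, and $D=1-P-N$ is positive if and only if $c>e$; see \cite[Theorem~1 and Proposition~3(ii)]{HM}. Put
\[
\lambda_t=c(1-a_t-b_t)>0,\qquad \delta_t=c(b_t-b_{t-1})>0,
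\]
so that $\lambda_t\to\lambda:=cD$ and $\delta_t\to0$.

The graph $G_n$ converges locally in probability to the Poisson tree (see \cite{vdH}). So for fixed $t\geq1$, the number of vertices of degree $j$ in $H_t$, divided by $n$, converges in probability to a limit $h_t(j)$. By Lemma~\ref{game} and Poisson thinning, $h_t(0)\leq\delta_t$ and
\begin{equation}\label{degrees}
h_t(1)=e^{-ca_t-\lambda_t}\lambda_t(1-e^{-\delta_t}),\qquad
h_t(j)=e^{-ca_t-\lambda_t}\frac{\lambda_t^j}{j!}\quad(j\geq2).
\end{equation}
Using the recursion, we find $\sum_jjh_t(j)=\lambda_t^2/c$. Therefore
\begin{equation}\label{mu}
\mu_t:=\frac{\sum_jj(j-1)h_t(j)}{\sum_jjh_t(j)}=c(1-b_t),\qquad
p_t:=\frac{2h_t(2)}{\sum_jjh_t(j)}=\mu_te^{-\lambda_t}.
\end{equation}

We also need some standard facts.

\begin{lemma}[Sparsity]\label{sparse}
There are constants $C_0,\gamma_0,r_0>0$ such that whp $G_n$ has the following properties.
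\begin{enumerate}[\rm (i)]
\item It has at most $cn$ edges, all degrees are at most $\log n$, and the sum of the cubes of the degrees is at most $C_0n$.
\item Every set of $u\leq\gamma_0n$ vertices spans at most $u+C_0u/\log(n/u)$ edges.
\item Every ball of radius $r_0\log n$ has at most $n^{1/4}$ vertices, and at most $n^{1/4}$ vertices lie on cycles of length at most $r_0\log n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from a union bound and Chebyshev's inequality.

For (ii), the expected number of $u$-sets spanning at least $u+j$ edges is at most $(en/u)^u(ecu/2n)^{u+j}$. For small $\gamma_0$ this is at most $B^u(u/n)^{j/2}$, with $B$ constant. Let $j$ be the least integer exceeding $C_0u/\log(n/u)$. For large $C_0$ the bound is at most $2^{-u}(u/n)^{1/4}$, whose sum over $u$ tends to $0$.

For (iii), comparison with a branching process and Minkowski's inequality bound the eighth moment of the size of a ball of radius $r\geq1$ by $B^r$, for another constant $B$. The expected number of vertices on cycles of length at most $r$ is at most $\sum_{j\leq r}c^j$. Now apply Markov's inequality with $r_0$ small.
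\end{proof}

Finally, fix $t\leq\infty$. Replacing $H_t$ by another graph with the same vertices and degrees changes neither the earlier rounds nor the number of edges of $G_n$. So $H_t$ is uniformly distributed given its degree sequence $(d_v)$.

We study it through the \df{pairing model}, a uniform pairing of the $m=\sum_vd_v$ half-edges. Any $j$ given disjoint pairs are all present with probability at most $(m-2j)^{-j}$. In all our applications $m$ has order $n$ and $\sum_vd_v^2=O(m)$, so the pairing gives a simple graph with probability bounded away from $0$ \cite{Janson}. Thus statements that hold whp transfer to $H_t$, as do upper bounds on expectations, up to a constant factor. We write
\[
\widehat\mu=\frac1m\sum_vd_v(d_v-1),\qquad \widehat g(u)=\frac1m\sum_vd_vu^{d_v-1}.
\]
For fixed $t$ we have $\widehat\mu\to\mu_t$ in probability, by Lemma~\ref{sparse}(i).

\section{Graphs without draws}

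In this section $c\leq e$. Then $1-N=P=e^{-cP}$, so $\mu_t\to cP$. This limit is less than $1$ if $c<e$, and equals $1$ if $c=e$.

\begin{proof}[Proof of Theorem~\ref{repair} for $c<e$]
Fix $t$ with $\mu_t<1$, and fix $\gamma>0$ with $\mu_t<1-2\gamma$. In the pairing model for $H_t$, the expected number of families of $k$ disjoint non-trivial paths of total length $\ell\leq\gamma m$ is at most
\[
\binom mk\binom\ell k\,\widehat\mu^{\,\ell-k}(1-2\gamma)^{-\ell}.
\]
Take $\ell=\ell_k:=\lceil Ck\log(en/k)\rceil$ with $C$ large. The bound is then at most $(k/en)^k$, and the sum of this over $1\leq k\leq n$ tends to $0$.

Paths can be shortened, so whp any $k$ disjoint non-trivial paths have total length less than $\ell_k$, for every $k$ with $\ell_k\leq\gamma m$. For the other $k$ the total length is at most $n=O(\ell_k)$. Hence $R_{H_t}(k)=O(\ell_k)$, and Lemma~\ref{peel} adds only $4tk$.
\end{proof}

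\begin{proof}[Proof of Theorem~\ref{critical}]
For (ii), Lemma~\ref{peel} gives $R_{G_n}(k)\leq|H_t|+4tk$. Since $\lambda_t,\delta_t\to0$, we can fix $t$ so that whp $|H_t|\leq\delta n/2$. Take $\epsilon=\delta/8t$.

For (i), fix $B>0$. By \eqref{mu} we have $p_t\to1$, so we can fix $t$ with $B\log(1/p_t)<1$. Let $\ell$ be an even integer with $\ell\sim B\log n$, and let $n_j$ be the number of vertices of degree $j$ in $H_t$. Let $X$ count the components that are paths with $\ell$ internal vertices. In the pairing model,
\[
\E X=(1+o(1))\frac{n_1^2}{2m}\Bigl(\frac{2n_2}m\Bigr)^\ell\to\infty.
\]
Distinct components are disjoint, so the same calculation gives $\E X(X-1)\leq(1+o(1))(\E X)^2$. Hence whp there is such a component $Q$.

Let $M$ consist of the perfect matching of the internal vertices of $Q$, a maximum matching of the rest of $H_t$, and the edges $aa^*$ of the first $t$ rounds. It has deficiency $1$. Every maximum matching of $G_n$ restricts to a maximum matching of $H_t$, and so contains the perfect matching of $Q$. Every augmenting path for $M$ therefore contains all $\ell+1$ edges of $Q$. Since $B$ is arbitrary, this proves (i).
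\end{proof}

\section{Forcing trees}

From here until the end of Section~\ref{sec-paths} we assume that $c>e$, so $\lambda>0$. As $t\to\infty$, the degree law \eqref{degrees} converges to the Poisson$(\lambda)$ law conditioned to be at least $2$. Let $\varphi$ be the generating function of this limit, and put
\[
g(u):=\frac{\varphi'(u)}{\varphi'(1)}=\frac{e^{\lambda u}-1}{e^\lambda-1}.
\]
This is the offspring generating function of the tree of drawn positions. We have $\mu_t\to g'(1)$ and
\begin{equation}\label{sub}
g'(0)g'(1)=\Bigl(\frac{\lambda}{2\sinh(\lambda/2)}\Bigr)^2<1.
\end{equation}
The left side equals $c^2P(1-N)$. It is the mean of the branching process in which one player always leaves the other a single move; compare \cite[Proposition~13]{HM}. We now turn \eqref{sub} into a statement about finite graphs.

An \df{alternating forest} in a graph is a subforest, with a root in each tree, in which every vertex at odd depth has exactly one child. Vertices at even depth are \df{outer} and the others are \df{inner}. The \df{size} of the forest is its number of outer vertices. A half-edge at an outer vertex is \df{free} if its edge is not in the forest. If $F$ has $k$ trees, then its number of free half-edges is
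\begin{equation}\label{free}
\fr(F)=2k+\sum_{v\text{ outer}}(d_v-2).
\end{equation}
Few free half-edges means that most moves from outer vertices are forced.

\begin{lemma}[Forcing]\label{force}
Fix $\kappa\in(0,1)$. Let $H$ be a uniform graph on at most $n$ vertices with a given degree sequence. Suppose that $m\geq\kappa n$, $\max_v d_v\leq\log n$, $\sum_vd_v^2\leq n/\kappa$, and
\begin{equation}\label{hyp}
\widehat\mu\,\widehat g(u)\leq(1-\kappa)u\quad\text{for some }u\in[\kappa,1].
\end{equation}
There are constants $\alpha,\omega,\gamma,C_1>0$ and $\eta\in(0,1)$, depending only on $\kappa$, with the following properties.
\begin{enumerate}[\rm (i)]
\item Whp, for all $k$, every alternating forest $F$ with $k$ trees and size $s\leq\gamma n$ has $\fr(F)\geq\eta s-C_1k\log(en/k)$.
\item For $t\geq1$ and real $b$, the expected number of vertices that are the root of an alternating tree $F$ of some size $s\in[t,\gamma n]$ with $\fr(F)\leq\eta s-b$ is at most $C_1ne^{-\alpha t-\omega b}$.
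\item Whp, whenever an alternating tree has size at most $\log^2n$ and all its free half-edges lead back to its own vertices, these half-edges lie on at most one edge.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=e^{-\omega}:=\kappa^2/2$. Choose $\alpha,\gamma>0$ so small that
\[
x:=\frac{e^{2\alpha}}{(1-4\gamma/\kappa)^2}\leq\frac{1-\kappa/2}{1-\kappa}.
\]
We claim that in the pairing model, for any $k$ given roots,
\begin{equation}\label{weight}
\E\sum_Fe^{2\alpha(s-k)}y^{\fr(F)}\leq1,
\end{equation}
where the sum is over alternating forests with these roots and size $s\leq\gamma n$.

Build $F$ outwards from its roots. A half-edge at an outer vertex, other than the one to its parent, is either free or starts a branch. For a branch we choose an ordered pair of half-edges at an inner vertex, in $\widehat\mu m$ ways, and then a half-edge at the next outer vertex. Each of the two new pairs contributes a factor at most $1/((1-4\gamma/\kappa)m)$ to the probability that $F$ is present.

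Ignoring the requirement that vertices be distinct only increases the sum. The total weight of branches with at most $j$ outer generations is therefore at most $T_j$, where
\[
T_0=0,\qquad T_{j+1}=x\,\widehat\mu\,\widehat g(y+T_j).
\]
By \eqref{hyp} and induction, $T_j\leq(1-\kappa/2)u$ and $y+T_j\leq u\leq1$. A root $v$ thus contributes a factor at most $u^{d_v}\leq1$, which proves \eqref{weight}.

Choose $\eta<\min(1,\alpha/\omega)$. A forest with $\fr(F)\leq\eta s-b$ has weight at least $e^{\alpha s-2\alpha k+\omega b}$ in \eqref{weight}. Taking $k=1$ gives (ii). Taking $b=C_1k\log(en/k)$ with $C_1$ large, and summing over the at most $(en/k)^k$ sets of roots, bounds the probability that (i) fails by a constant times $\sum_k(k/en)^k=o(1)$.

For (iii), the expected number of trees of size at most $\log^2n$ with $f$ free half-edges is at most $ny^{-f}$. If such a tree violates (iii), its vertices span at least $j=\max(2,\lceil f/2\rceil)$ further edges. These vertices carry at most $2\log^3n$ half-edges, so this has conditional probability at most $(B\log^6n/n)^j$ for a constant $B$. Since $y^{-f}\leq y^{-2j}$, the sum over $f$ tends to $0$.
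\end{proof}

By \eqref{sub}, we have $g'(1)g(u)<u$ for small $u>0$. Hence for a large fixed $t_0$, the graph $H_{t_0}$ satisfies the hypotheses of Lemma~\ref{force} whp. We deduce that peeling ends quickly.

\begin{prop}[Length of peeling]\label{length}
There is a constant $C$ such that whp $|H_t\setminus K|\leq Cne^{-t/C}$ for all $t\geq0$. Moreover, $|K|/n$ converges in probability to a positive constant, and the empirical degree law of $K$ converges in probability to the law with generating function $\varphi$.
\end{prop}

\begin{proof}
Work in $H=H_{t_0}$, on the event that the hypotheses and conclusion (i) of Lemma~\ref{force} hold, together with Lemma~\ref{sparse}. Let $v\in I$ be deleted in round $r\geq t_0$. Each neighbour of $v$ in $H$ lies in $A$, and all but at most one of them are deleted before round $r$. If $r>t_0$, then one of them is deleted in round $r-1$.

Let $S(v)$ be the smallest set that contains $v$, and that contains $a^*$ whenever $a$ is an $H$-neighbour of one of its elements and is deleted before that element. Its size $s$ is at least $r-t_0+1$. Exploring from $v$, with $a^*$ as the child of $a$, gives an alternating tree $F$ with outer set $S(v)$. All but at most one of its free half-edges lead to its own inner vertices. So its $2s-1$ vertices span at least $2s-3+\fr(F)$ edges. If $s\leq\log^3n$, then Lemma~\ref{sparse}(ii) gives
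\begin{equation}\label{closed}
\fr(F)\leq2+\eta s/2,
\end{equation}
and Lemma~\ref{force}(i) gives $s\leq C'\log n$ for a constant $C'$.

The set $S(v)$ consists of $v$ and at most $\log n$ sets $S(a^*)$ from earlier rounds. By induction on $r$, therefore, $s\leq1+C'\log^2n\leq\log^3n$, and \eqref{closed} holds for every $v$.

Each round deletes at least as many vertices of $I$ as of $A$. So by Lemma~\ref{force}(ii) with $b=-2$, the expectation of $|H_t\setminus K|$ on our event is at most $C''ne^{-\alpha t}$ for $t\geq t_0$. Together with \eqref{degrees} and Lemma~\ref{sparse}(i), this gives the limits for $|K|/n$ and for the degrees of $K$.

For fixed $t\geq t_0$, the ratio $|H_t\setminus K|/n$ therefore converges in probability to a constant, which is at most $C''e^{-\alpha t}$. If $t_n\to\infty$ slowly enough, the required bound thus holds whp for all $t\leq t_n$. For $t>t_n$, use Markov's inequality with threshold $ne^{-\alpha t/2}$, and a union bound.
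\end{proof}

In particular, $K$ also satisfies the hypotheses of Lemma~\ref{force} whp.

\section{Expansion}

Lemma~\ref{force} controls small subsets of the core. In this section we deal with large ones. Let $\Gamma(S)$ be the set of vertices of $K$ with a neighbour in $S$; it may intersect $S$. Let $\vol(S)=\sum_{v\in S}d_v$.

We use the following theorem of Bordenave, Lelarge and Salez \cite[Theorem~3]{BLS}. Suppose that a sequence of finite graphs converges locally to the unimodular Galton-Watson tree whose degree law has finite mean and generating function $\phi$. Then the proportion of vertices exposed by a maximum matching converges to $\max_{[0,1]}\Psi_\phi$, where
\[
\Psi_\phi(x)=x\phi'(1-x)+\phi(1-x)+\phi\Bigl(1-\frac{\phi'(1-x)}{\phi'(1)}\Bigr)-1.
\]
By passing to subsequences, the same holds with both convergences in probability. Proposition~\ref{length} and the local limit theorem for the pairing model \cite{vdH} show that this applies to $K$ with $\phi=\varphi$.

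\begin{prop}[Large sets]\label{expand}
Whp a maximum matching of $K$ exposes $o(n)$ vertices. For every $\beta>0$ there is $\xi>0$ such that whp every $S\subseteq K$ with $|S|\geq\beta n$ and $|K\setminus S|\geq\beta n$ satisfies $|\Gamma(S)|\geq|S|+\xi n$.
\end{prop}

\begin{proof}
\emph{Fixed points.} We have $\Psi_\varphi(0)=\Psi_\varphi(1)=0$ and
\[
\Psi_\varphi'(x)=\varphi''(1-x)\psi(x),\qquad \psi(x):=g(1-g(1-x))-x.
\]
The function $\psi$ vanishes at $0$ and $1$, and has negative derivative at both points by \eqref{sub}. Also $\log(1+\psi'(x))$ equals a constant minus $\lambda g(1-x)+\lambda x$, so it is strictly concave. Hence $\psi'$ has at most two zeros, and $\psi$ has exactly one zero in $(0,1)$.

It follows that $\Psi_\varphi<0$ on $(0,1)$, and that $\Psi_\varphi'=0$ and $\Psi_\varphi''<0$ at both endpoints. In particular $\max\Psi_\varphi=0$, which gives the first assertion.

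\medskip\emph{Thinning.} Fix an integer $J$ and a small $\tau>0$, and put $w(j)=\min(j,J)/J$. Delete each vertex $v$ of $K$ independently with probability $\tau w(d_v)$. Write $\varphi(x)=\sum_j\pi_jx^j$. The remaining graph converges locally to the unimodular Galton-Watson tree with
\[
\varphi_\tau(x)=\frac{\sum_j\pi_j(1-\tau w(j))\,(q+(1-q)x)^j}{\sum_j\pi_j(1-\tau w(j))},\qquad q=\tau\,\frac{\sum_jj\pi_jw(j)}{\sum_jj\pi_j}.
\]
Since $\pi_0=\pi_1=0$, we have $\varphi_\tau(0)=O(\tau^2)$ and $\varphi_\tau'(0)=O(\tau)$. Substitution shows that $\Psi_{\varphi_\tau}$ is $O(\tau^2)$ at both endpoints. Moreover $\Psi_{\varphi_\tau}-\Psi_\varphi$ and its first two derivatives are $O(\tau)$ on $[0,1]$. By the previous step, $\max\Psi_{\varphi_\tau}=O(\tau^2)$.

So there is a constant $B$ such that whp, conditional on $K$, the expected number of vertices exposed by a maximum matching of the thinned graph is at most $B\tau^2n$. Fix such a $K$, take any $S\subseteq K$, and put $T=\Gamma(S)$. The number of exposed vertices is at least the number of survivors in $S$ minus the number in $T$. Taking expectations gives
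\[
|S|-|T|+\tau\Bigl(\sum_{v\in T}w(d_v)-\sum_{v\in S}w(d_v)\Bigr)\leq B\tau^2n.
\]
If $|T|\leq|S|+\xi n$, it follows that
\[
\vol(T)-\vol(S)\leq J(B\tau+\xi/\tau)n+\sum_v(d_v-J)_+.
\]
Given $\epsilon>0$, we can choose $J$, then $\tau$, then $\xi$, so that the right side is at most $\epsilon m$.

\medskip\emph{Counting cuts.} Colour each vertex $v$ by the pair $(\mathbf 1_{v\in S},\mathbf 1_{v\in T})$. Call an edge \df{proper} if the colour of one end is the reversal of the colour of the other. An improper edge contains a half-edge at $T$ whose partner is not at $S$. So there are at most $\vol(T)-\vol(S)\leq\epsilon m$ improper edges.

Let $x_i$ be the proportion of half-edges with colour $i$. The assumptions on $S$ give $\max_ix_i\leq1-\beta_1$, where $\beta_1>0$ depends only on $\beta$ and $c$. It suffices to show that, for small $\epsilon$, whp no colouring has both of these properties.

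Put $\mathcal H=-\sum_ix_i\log x_i$. If $m_i$ half-edges of colour $i$ remain after the improper pairs are chosen, the number of ways to pair them properly is either zero or $(m_{00}-1)!!\,(m_{11}-1)!!\,m_{01}!$. By Stirling's formula, a given colouring has at most $\epsilon m$ improper edges with probability at most $\exp(-m\mathcal H/2+\epsilon'm)$, where $\epsilon'\to0$ as $\epsilon\to0$.

On the other hand, expand the product $\prod_v\sum_ix_i^{d_v/2}$. Each colouring with proportions $(x_i)$ contributes $e^{-m\mathcal H/2}$. The factor for $v$ equals $1$ if $d_v=2$, and is at most $(1-\beta_1)^{1/2}$ if $d_v\geq3$. Order $n$ vertices have degree at least $3$. So there are at most $\exp(m\mathcal H/2-\beta_2n)$ such colourings, with $\beta_2>0$ independent of $\epsilon$. There are only polynomially many vectors $(x_i)$, and a union bound completes the proof.
\end{proof}

\section{Augmenting paths}\label{sec-paths}

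We now prove Theorem~\ref{repair} for $c>e$. We work in $K$, on the event that Lemma~\ref{sparse}, Lemma~\ref{force}(i) and (iii), and Proposition~\ref{expand} hold. The last is needed for only one value of $\beta$. Call a vertex \df{good} if every alternating tree rooted there, of size $s\leq\gamma n$, has at least $\eta s-\log\log n$ free half-edges. By Lemma~\ref{force}(ii) we may also assume that all but $o(n)$ vertices are good. None of these conditions refers to a matching, so our conclusions hold for all matchings simultaneously.

Given a matching $M$, an \df{$M$-forest} is an alternating forest whose roots are exposed, and in which each inner vertex is matched to its child. If $F'$ is a union of trees of an $M$-forest $F$, let $\partial F'$ be the set of vertices outside $F$ that are adjacent to an outer vertex of $F'$.

An exposed vertex in $\partial F'$ gives an augmenting path. Otherwise $\partial F'$ meets at least $|\partial F'|/2$ edges of $M$, all disjoint from $F$. In one \df{stage} we may attach any selection of these edges to $F'$. This increases the height by at most $2$. By \eqref{free} it does not decrease $\fr(F')$, since $K$ has minimum degree at least $2$.

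\begin{lemma}[Growth]\label{grow}
There are constants $\gamma_1,C_2>0$ with the following property. Let $F$ be an $M$-forest with $k$ trees, and let $F'$ be a union of some of them. Suppose that $F'$ has size $s\leq\gamma_1n$ and that $F$ has at most $4s$ vertices. Then
\begin{equation}\label{boundary}
|\partial F'|\geq\min\Bigl\{s,\ \frac{\fr(F')}2-k-\frac{5C_0s}{\log(n/5s)}\Bigr\}.
\end{equation}
If also $s\geq s_k:=C_2k\log(en/k)$, then $|\partial F'|\geq\eta s/8$.
\end{lemma}

\begin{proof}
Choose $\gamma_1\leq\min(\gamma,\gamma_0/5)$ so small that the last term in \eqref{boundary} is at most $\eta s/16$. If $|\partial F'|<s$, then $F$ and $\partial F'$ together have at most $5s$ vertices. They span at least $|F|-k+\fr(F')/2$ edges, so Lemma~\ref{sparse}(ii) gives \eqref{boundary}. For large $C_2$ and $s\geq s_k$ we have $k\leq\eta s/16$, and $\fr(F')\geq\eta s/2$ by Lemma~\ref{force}(i).
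\end{proof}

Once two sets of trees are large, we can join them. Put $\beta=\gamma_1/3$, let $\xi$ be given by Proposition~\ref{expand} for $\beta/4$, and put $\beta'=\min(\beta,\xi)/12$.

\begin{lemma}[Joining]\label{join}
Fix $r$, and let $n$ be large. Let $M$ expose at most $\beta'n$ vertices. Let $F$ be an $M$-forest whose trees are divided into two groups, each of total size at least $\beta n$. Suppose that $F$ was grown in at most $r$ stages from an $M$-forest $F_0$ with at most $\beta'n$ vertices. Then $M$ has an augmenting path of length at most twice the height of $F$, plus $4/\xi+2$.
\end{lemma}

\begin{proof}
Put $j=\lceil2/\xi\rceil$ and $\ell=4r+2j$. Let $W$ consist of the exposed vertices, the vertices of $F_0$, and the vertices within distance $\ell+1$ of a cycle of length at most $\ell$, together with the $M$-partners of all these. By Lemma~\ref{sparse}(iii), $|W|\leq3\beta'n\leq\min(\beta,\xi)n/4$.

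Let $X$ and $Y$ be the sets of outer vertices outside $W$ in the two groups. Each has at least $3\beta n/4$ elements. Write $M(\cdot)$ for the partner map, and define
\[
X_0=X,\qquad X_{i+1}=X_i\cup M(\Gamma(X_i)\setminus W).
\]
As long as $|K\setminus X_i|\geq\beta n/4$, Proposition~\ref{expand} gives $|X_{i+1}|\geq|X_i|+3\xi n/4$. Hence $|K\setminus X_j|<\beta n/4$, and $X_j$ contains $M(y)$ for some $y\in Y$. This is an inner vertex, so it is not in $X_0$.

Trace back from $M(y)$, using at each step the first time that a vertex entered the sets $X_i$. We obtain an alternating walk from some $x\in X$ to $y$ that avoids $W$, has length at most $2j-1$, and begins and ends with edges outside $M$. Extend it by the tree paths from $x$ and $y$ to their roots. The result is an alternating walk between two exposed vertices.

We check that it is a path. Its initial and final portions in $F_0$ lie in different trees, and the middle portion avoids $F_0$. The middle portion is a non-backtracking walk through $x$ of length at most $\ell$. A repeated vertex in it would give a cycle of length at most $\ell$ within distance $\ell$ of $x$, which is impossible since $x\notin W$.
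\end{proof}

We first treat two exposed vertices. A \df{cycle component} is a component of $K$ that is a cycle.

\begin{lemma}[Two exposed vertices]\label{two}
Suppose that $M$ exposes at most $\beta'n$ vertices, two of which lie outside cycle components. Then $M$ has an augmenting path of length $O(\log n)$.
\end{lemma}

\begin{proof}
It suffices to find a larger matching that differs from $M$ in $O(\log n)$ edges. We may therefore modify $M$ along the way. We may also assume that no exposed vertex ever appears in the boundary of one of our trees.

\medskip\emph{Moving an exposed vertex.} Let $v$ be exposed and outside cycle components. Grow an $M$-tree $F$ from $v$, one matching edge at a time, until it has size at least $s_1=O(\log n)$.

Suppose that we get stuck, with $\partial F=\emptyset$. By \eqref{free} and Lemma~\ref{force}(iii), there are exactly two free half-edges, and they form one edge. All outer vertices then have degree $2$, so $F$ is a path, and the extra edge closes it into an odd cycle. Some vertex $v'$ of this cycle has degree at least $3$. Shift the matching around the cycle to expose $v'$ instead of $v$, and start again from $v'$. Now there are always at least three free half-edges, so we cannot get stuck.

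From size $s_1$ onwards, Lemma~\ref{grow} lets us multiply the size by $1+\eta/16$ at each stage. We reach size $\lfloor\gamma_1n\rfloor$ with height $O(\log n)$. Switching $M$ along a tree path exposes any chosen outer vertex instead of the root, and leaves the other exposed vertices unchanged.

\medskip\emph{Growing two trees.} Put $s_0=\lceil2\eta^{-1}\log\log n\rceil$. By Lemma~\ref{sparse}(iii), all but $o(n)$ vertices are good and have an acyclic ball of radius $2s_0$. Applying the first step twice, we may assume that two such vertices are exposed and that their balls are disjoint.

Grow an $M$-tree of size $s_0$ from each. We cannot get stuck, since the balls are acyclic. The roots are good, so each tree now has at least $\log\log n$ free half-edges.

Continue to grow both trees, keeping their sizes equal to a common value $s$. While $s<s_2=O(\log n)$, the bound \eqref{boundary} gives each tree at least $\frac12\log\log n-O(1)\geq4$ boundary vertices. So we can attach a different matching edge to each. When $s\geq s_2$, each boundary meets at least $\eta s/16$ matching edges, and we can attach $\lfloor\eta s/32\rfloor$ to each tree without using any edge twice.

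Both trees reach size $\lfloor\gamma_1n\rfloor$ with height $O(\log n)$. Let $F_0$ be the forest at the last stage when it has at most $\beta'n$ vertices. Only a bounded number of stages follow, so Lemma~\ref{join} applies.
\end{proof}

By Proposition~\ref{expand} and Lemma~\ref{two}, a maximum matching of $K$ exposes at most one vertex outside cycle components. Within cycle components, every set $S$ satisfies $|\Gamma(S)|\geq|S|$. Hence
\begin{equation}\label{hall}
|\Gamma(S)|\geq|S|-1\qquad\text{for all }S\subseteq K.
\end{equation}

\begin{prop}[Paths in the core]\label{core}
Whp every matching of $K$ of deficiency $j\geq1$ has an augmenting path of length $O(\log(en/j))$.
\end{prop}

\begin{proof}
Let the matching $M$ expose $k\geq2j$ vertices. We find a path of length $O(\log(en/k))$. Choose $\epsilon_0\in(0,\beta')$ so small that $s_k\leq\beta'n/8$ whenever $k\leq\epsilon_0n$. A small constant $\zeta\in(0,1/2)$ is chosen below.

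If $k>\epsilon_0n$, then $j\geq k/3$ by Proposition~\ref{expand}. There are $j$ disjoint augmenting paths, so one has bounded length.

If $k<n^{1-\zeta}$, we need a path of length $O(\log n)$. Take any augmenting path. If it lies outside cycle components, apply Lemma~\ref{two}. Otherwise it is already short enough. Indeed, a path of even length in a cycle component is an alternating tree with two free half-edges, so Lemma~\ref{force}(i) shows that cycle components have $O(\log n)$ vertices.

Finally suppose that $n^{1-\zeta}\leq k\leq\epsilon_0n$. Grow an $M$-forest $F$ with all $k$ exposed vertices as roots. We will use at most $C_3\log(en/k)$ stages, where $C_3$ does not depend on $\zeta$. Choose $\zeta$ so that the height then stays below $\frac13r_0\log n$.

An edge between outer vertices of different trees gives the required path, so assume that none occurs. An edge between outer vertices of one tree closes a cycle of length at most $r_0\log n$. Hence at most $n^{1/4}$ outer vertices have an outer neighbour. If $F$ has size $s$, it has $s-k$ inner vertices. Applying \eqref{hall} to its outer vertices gives
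\[
|\partial F|\geq(s-1)-(s-k)-n^{1/4}\geq k/2.
\]
So we can add $\lceil k/4\rceil$ outer vertices per stage, and we reach size $s_k$ in $O(\log(en/k))$ stages. By Lemma~\ref{grow}, a further $O(\log(en/k))$ stages, each multiplying the size by about $1+\eta/16$, take us to size $\lfloor\gamma_1n\rfloor$.

Each tree has at most $n^{1/4}$ vertices, by Lemma~\ref{sparse}(iii). We can therefore divide the trees into two groups, each of total size at least $\beta n$. Apply Lemma~\ref{join}, with $F_0$ the forest at the last stage when it has at most $\beta'n$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{repair} for $c>e$]
Repeated use of Proposition~\ref{core} gives
\[
R_K(k)=O\Bigl(\sum_{j=1}^k\log(en/j)\Bigr)=O(k\log(en/k)).
\]
By Proposition~\ref{length}, there is $t=O(\log(en/k))$ with $|H_t\setminus K|\leq k$. Lemma~\ref{peel} now gives $R_{G_n}(k)\leq R_K(k)+2k+4tk$, as required.
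\end{proof}

\section{Counting and sampling}

In this section $c>0$ is arbitrary. By the Heilmann-Lieb theorem \cite{HL}, the matching polynomial $\sum_k(-1)^km_k(G_n)\theta^{n-2k}$ has $n$ real roots, placed symmetrically about $0$. Let $\rho^{(n)}$ be their empirical distribution. Exactly $\nu=\nu(G_n)$ of the roots are positive. Taking products over these,
\begin{equation}\label{roots}
m_\nu=\prod_{\theta>0}\theta^2,\qquad
\frac{\sum_km_kz^k}{m_\nu z^\nu}=\prod_{\theta>0}\Bigl(1+\frac1{z\theta^2}\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{count}]
By \eqref{roots}, we have $\frac1n\log m_\nu=\int_{\theta\neq0}\log|\theta|\,d\rho^{(n)}$.

We first recall why $\rho^{(n)}\to\rho_c$ weakly in probability. By Godsil's theorem \cite{Godsil}, the sum of the $j$th powers of the roots counts the closed tree-like walks of length $j$. These agree with ordinary closed walks at any vertex whose ball of radius $j$ is acyclic. By Lemma~\ref{sparse}, each moment of $\rho^{(n)}$ thus differs by $o(1)$ from the corresponding moment of the empirical eigenvalue distribution. The latter moments converge in probability to those of $\rho_c$, which determine $\rho_c$ \cite{KSV}.

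The second moment of $\rho^{(n)}$ is at most $2c$ whp, so large $|\theta|$ cause no difficulty. It remains to control the small non-zero roots.

Fix $\delta\in(0,c)$, and put $h=\delta\log(ec/\delta)$. By Theorem~\ref{repair} or Theorem~\ref{critical}(ii), there is $\epsilon>0$ such that whp $R_{G_n}(\epsilon n)\leq\delta n$. There are at most $e^{hn}$ sets of at most $\delta n$ edges. So at most $m_\nu e^{hn}$ matchings have deficiency at most $\epsilon n$. The total number of matchings is at most $2^{cn}$. Taking $z=2^{c/\epsilon}$, we obtain whp
\[
\frac{\sum_km_kz^k}{m_\nu z^\nu}\leq e^{hn}+2^{cn}z^{-\epsilon n}\leq e^{2hn}.
\]
For $0<|\theta|<1/z$ we have $1+1/(z\theta^2)\geq1/|\theta|$. So \eqref{roots} gives whp
\[
\int_{0<|\theta|<1/z}\bigl|\log|\theta|\bigr|\,d\rho^{(n)}\leq4h.
\]
By weak convergence, the same bound holds for $\rho_c$. In particular, the integral defining $\sigma(c)$ converges absolutely.

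Let $\chi$ be a continuous function with values in $[0,1]$ that vanishes near $0$ and equals $1$ for $|\theta|\geq1/z$. Then $\int\chi(\theta)\log|\theta|\,d\rho^{(n)}\to\int\chi(\theta)\log|\theta|\,d\rho_c$ in probability. Hence whp $|\frac1n\log m_\nu-\sigma(c)|\leq9h$. Since $h\to0$ as $\delta\to0$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{alg}]
Each phase of the Micali-Vazirani algorithm \cite{MV} increases the length of a shortest augmenting path, so (i) is immediate from Theorem~\ref{repair}.

For (ii), every matching of deficiency $1$ is obtained from a maximum matching by switching along a path of length at most $C\log(en)$. By Markov's inequality there is a constant $B$ such that whp $G_n$ has at most $n^B$ such paths. Hence $\sum_{\theta>0}\theta^{-2}=m_{\nu-1}/m_\nu\leq n^B$. By \eqref{roots}, the monomer-dimer model with $z=n^B$ gives probability at least $1/e$ to the maximum matchings, and it is uniform on them.

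Jerrum and Sinclair \cite{JS} show that on any $n$-vertex graph the monomer-dimer model with $z\geq1$ can be sampled within total variation distance $\epsilon$ in time polynomial in $n$, $z$ and $\log(1/\epsilon)$. Take $O(\log(1/\epsilon))$ sufficiently accurate samples, and return the first that is a maximum matching. If there is none, return any maximum matching.
\end{proof}

\end{document}
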